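\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\rm fin}}
\newcommand{\G}{\Gamma}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\pi_{\rm fin}}
\newcommand{\tpf}{\tilde{\pi}_{\rm fin}}
\newcommand{\tl}{\tilde{\lambda}}

\begin{document}

\title[The image of the Siegel operator]{Theta series and the image of the Siegel operator for holomorphic differential forms}
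\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degrees in which the holomorphic differential forms on Siegel modular varieties of arbitrary level are spanned by theta series, and the coranks in which the Siegel operator on these forms is surjective. Both answers follow from a single criterion on the weight, which also covers forms with coefficients. When the criterion fails, symmetric squares of elliptic modular forms give cusp forms which are neither theta series nor boundary values.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Fix $g>1$, and let $X$ be the quotient of the Siegel upper half space of genus $g$ by a neat arithmetic subgroup of $\Sp(2g,\Q)$. Weissauer \cite{We1} showed that the degree of a nonzero holomorphic form on $X$ is one of the numbers
\[
k(\alpha)=g(g+1)/2-\alpha(\alpha+1)/2, \qquad 0\leq \alpha\leq g,
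\]
and that the forms of degree $k(\alpha)$ are the modular forms of weight $\lambda(\alpha)=((g+1)^{m},m^{\alpha})$, where $m=g-\alpha$. Suppose $0<\alpha<g$. At a cusp of corank $r\leq\alpha$, the Siegel operator $\Phi^{r}$ sends such a form to a modular form of genus $g-r$ and weight $\lambda(\alpha)'=((g+1)^{m},m^{\alpha-r})$. Ma \cite{Ma} identified $\Phi^{r}$ with the restriction of differential forms to the Kuga variety which lies over the cusp in the toroidal boundary.

This leaves open which forms on the Kuga variety are restrictions. A second problem is as old as the subject. The classical source of holomorphic forms of non-top degree is theta series with pluriharmonic coefficients in $2m$ variables, and one would like to know whether there are any others. The two problems turn out to be governed by the same inequality. We write $\G_{g}(N)$ for the principal congruence subgroup of level $N$ and $X_{g}(N)$ for the corresponding variety.

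\begin{theorem}\label{thm: forms}
Let $0<\alpha<g$.

(1) Theta series span the holomorphic $k(\alpha)$-forms on all Siegel modular varieties of genus $g$ if and only if $g\leq 3\alpha$.

(2) Let $1\leq r\leq \alpha$. If $2r\leq 3\alpha-g$, the Siegel operator
\[
\Phi^{r}\colon H^{0}(X_{g}(N),\Omega^{k(\alpha)})\to M_{\lambda(\alpha)'}(\G_{g-r}(N))
\]
is surjective for every $N\geq 3$ which is odd or divisible by $8$. If $2r>3\alpha-g$, there is a cusp form of weight $\lambda(\alpha)'$ which is not the boundary value of a holomorphic $k(\alpha)$-form of any level.
\end{theorem}

In (1) the level of the theta series is not prescribed. The first assertion of (2) means that the constraint on boundary values found in \cite{Ma} Theorem 1.1 is the only one in that range: a form on the Kuga variety with values in the sub vector bundle described there always extends to the modular variety.

Since the Siegel operator does not preserve the weights $\lambda(\alpha)$, we work with a larger class of weights. Let $g=m+\alpha$ with $m\geq 1$ and $\alpha\geq 0$. A weight of \textit{type $(m,\alpha)$} is a highest weight for $\GL(g,\C)$ of the form
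\[
\lambda=(\lambda_{1},\cdots,\lambda_{m},m^{\alpha}), \qquad \lambda_{1}\geq\cdots\geq\lambda_{m}>m.
\]
We call it \textit{regular} if $\lambda_{m}\geq g+1$. A regular $\lambda$ is the weight of the holomorphic $k(\alpha)$-forms with coefficients in the local system of highest weight $\lambda-\lambda(\alpha)$. Let $e(\lambda)$ be the largest number of equal terms among $\lambda_{1},\cdots,\lambda_{m}$. If $\alpha>0$, we denote by $M_{\lambda}$ the space of modular forms of weight $\lambda$ for all congruence subgroups. If $\alpha=0$, the same symbol denotes the space of cusp forms. Our main result is the following.

\begin{theorem}\label{thm: main}
For a regular weight $\lambda$ of type $(m,\alpha)$ the following are equivalent.

(1) $e(\lambda)\leq 2\alpha$.

(2) $M_{\lambda}$ is spanned by theta series in $2m$ variables.

(3) The Siegel operator $\Phi\colon M_{(\lambda,m)}\to M_{\lambda}$ from genus $g+1$ is surjective.

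\noindent
If these conditions hold and $N\geq 1$ is odd or divisible by $8$, then
\[
\Phi^{r}\colon M_{(\lambda,m^{r})}(\G_{g+r}(N))\to M_{\lambda}(\G_{g}(N))
\]
is surjective for every $r\geq 1$. If they fail, $M_{\lambda}$ contains a nonzero cusp form which is orthogonal to the image of $\Phi$ and to all theta series in $2m$ variables.
\end{theorem}

When $\alpha>g/2$, the forms are singular, and (2) is part of the theory of singular modular forms of Freitag and Howe (\cite{Fr1}, \cite{Fr2}, \cite{Ho1}). The $2$-forms in genus $2$ were treated by Weissauer \cite{We3}. In level one, the basis problem and the image of the Siegel operator were studied by B\"ocherer \cite{Bo} and Weissauer \cite{We2}. Theorem \ref{thm: main} says that what decides these questions is not singularity of the weight, but the repetitions in it. For instance, every modular form of weight $(\lambda_{1}>\cdots>\lambda_{g-1},\, g-1)$ with $\lambda_{g-1}>g$ is a combination of theta series. For differential forms with constant coefficients, theta series suffice up to degree about $\frac{8}{9}\dim X$, and in no degree beyond.

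The implication $(1)\Rightarrow(2)$ follows a strategy of Bergeron--Millson--M{\oe}glin \cite{BMM}, who obtained a one-third bound for orthogonal groups: Arthur's classification forces a pole of a standard $L$-function, and a pole forces a theta lift. For cusp forms the second step is a theorem of Kudla--Rallis \cite{KR}. But the forms seen by the Siegel operator are precisely the non-cuspidal ones. For orthogonal groups, residual forms were dealt with in \cite{BLMM}. Here we show that the boundary behavior of holomorphic forms makes the doubling integral converge directly, for a suitable choice of section.

We rely on Arthur's classification \cite{Ar} for the split symplectic groups, whose remaining hypotheses are supplied by the preprints \cite{AGIKMS} and \cite{HD}. It has been applied to holomorphic forms of level one in \cite{CPT} and, in the orthogonal case, in \cite{HM}. When $e(\lambda)>2\alpha+1$, we prove that the image of $\Phi$ is a proper subspace, but we do not determine it; see Remark \ref{remark: beyond}.

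In \S\ref{sec: modular} we estimate the growth of modular forms of type $(m,\alpha)$ and recall theta series. The doubling argument is given in \S\ref{sec: doubling}. In \S\ref{sec: Arthur} we prove the equivalences in Theorem \ref{thm: main}, and in \S\ref{sec: level} we descend to fixed level and deduce Theorem \ref{thm: forms}.

We write $G=G_{g}=\Sp(2g)$ and $[G]=G(\Q)\backslash G(\A)$. The complexified Lie algebra of $G(\R)$ is $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}^{+}\oplus\mathfrak{p}^{-}$, and $K\simeq{\rm U}(g)$ is the standard maximal compact subgroup. The symbols $\times$ and $\rtimes$ between representations denote normalized parabolic induction. A quadratic character may be trivial.

\section{Modular forms and theta series}\label{sec: modular}

Throughout this section $\lambda$ is a weight of type $(m,\alpha)$, not necessarily regular. We denote by $(\rho_{\lambda},\C^{g}_{\lambda})$ the corresponding representation of $\GL(g,\C)$.

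\subsection{Growth at the boundary}\label{ssec: growth}

Let $f=\sum_{T}a(T)\exp(2\pi i\tr(TZ))$ be an element of $M_{\lambda}$. For $0\leq r\leq\alpha$ let $\C^{g}_{\lambda}[r]\subset\C^{g}_{\lambda}$ be the subspace on which the upper left block $\GL(r,\C)$ acts by $\det^{m}$. It is stable under lower triangular matrices, and the lower right block acts on it irreducibly with highest weight $(\lambda_{1},\cdots,\lambda_{m},m^{\alpha-r})$. Suppose that the first $r$ rows of $T$ vanish. Then by \cite{We1} \S 2 (see also \cite{Ma} Proposition 3.1),
\begin{equation}\label{eqn: Fourier}
a(T)\in \C^{g}_{\lambda}[r] \;\; \textrm{if } r\leq\alpha, \qquad a(T)=0 \;\; \textrm{if } r>\alpha.
\end{equation}
For $\alpha=0$ this holds by our definition of $M_{\lambda}$.

By strong approximation $f$ defines a function $F_{f}\colon[G]\to\C^{g}_{\lambda}$, given on $G(\R)$ by $F_{f}(x)=\rho_{\lambda}(Ci+D)^{-1}f(x\cdot i1_{g})$, where $(C,D)$ is the lower half of $x$. In this way $M_{\lambda}$ is an admissible representation of $G(\Af)$. Let $\mathcal{A}_{\lambda}$ be the $(\mathfrak{g},K)$-module of automorphic forms generated by the components of all the $F_{f}$.

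Let $A^{+}\subset G(\R)$ be the set of $t=\diag(t_{1},\cdots,t_{g},t_{1}^{-1},\cdots,t_{g}^{-1})$ with $t_{1}\geq\cdots\geq t_{g}\geq 1$. By reduction theory there is a compact set $\Omega\subset G(\A)$ such that every continuous function $F\geq 0$ on $[G]$ satisfies
\begin{equation}\label{eqn: Siegel set}
\int_{[G]}F \; \ll \; \int_{A^{+}}\sup_{\omega\in\Omega}F(t\omega)\prod_{i=1}^{g}t_{i}^{-2(g-i+1)}\,d^{\times}t.
\end{equation}

\begin{lemma}\label{lem: growth}
Let $\phi\in\mathcal{A}_{\lambda}$. For every $R>0$ we have
\[
|\phi(t\omega)| \ll (t_{1}\cdots t_{\alpha})^{m}\,t_{\alpha+1}^{-R},
\]
uniformly for $t\in A^{+}$ and for $\omega$ in a compact subset of $G(\A)$.
\end{lemma}

\begin{proof}
First let $\phi$ be a component of $F_{f}$. The finite part of $\omega$ replaces $f$ by one of finitely many translates, and $K$ acts through a bounded set of matrices. So we may assume that $\omega$ lies in a compact subset of the standard Borel subgroup of $G(\R)$. Then so does $t\omega t^{-1}$. Writing $d=\diag(t_{1},\cdots,t_{g})$, we get
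\[
F_{f}(t\omega)=\rho_{\lambda}(d)\rho_{\lambda}(b)f(Z), \qquad {\rm Im}(Z)\geq c\,d^{2},
\]
where $b$ is lower triangular and bounded, and $c>0$ is a constant.

Consider the part of the Fourier series where the first nonzero row of $T$ is the $(r+1)$-st. By \eqref{eqn: Fourier} only $0\leq r\leq\alpha$ occurs, and
\[
\|\rho_{\lambda}(d)\rho_{\lambda}(b)a(T)\| \ll (t_{1}\cdots t_{r})^{m}\,t_{r+1}^{|\lambda|}\,\|a(T)\|.
\]
Since $T$ is positive-semidefinite with bounded denominator, there is $c'>0$ with $\tr(T\,{\rm Im}(Z))\geq c'(\tr T+t_{r+1}^{2})$. The Fourier series converges absolutely at $ic'1_{g}$. Hence this part is $O((t_{1}\cdots t_{r})^{m}t_{r+1}^{-R})$, which is within the required bound.

By Harish-Chandra's theorem, an automorphic form is its own convolution with a smooth function of compact support on $G(\R)$. Its derivatives are therefore also convolutions of it with such functions, and they inherit the bound.
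\end{proof}

We have $2m-2(g-i+1)<0$ for $i\leq\alpha$. Thus Lemma \ref{lem: growth} and \eqref{eqn: Siegel set} show that $\mathcal{A}_{\lambda}\subset L^{2}([G])$, a fact due to Weissauer \cite{We1}. Consequently $M_{\lambda}$ is an orthogonal direct sum of irreducible representations. An irreducible subrepresentation $\pf\subset M_{\lambda}$ generates a discrete automorphic representation
\[
\pi=L(\lambda)\otimes\pf\subset\mathcal{A}_{\lambda},
\]
where $L(\lambda)$ is the irreducible lowest weight module with lowest $K$-type $\lambda$. We call $\pi$ a \textit{constituent} of $M_{\lambda}$. Conversely, the lowest $K$-type of a discrete automorphic representation with real component $L(\lambda)$ consists of holomorphic modular forms, so such a representation is a constituent. (If $\alpha=0$, then $L(\lambda)$ is in the discrete series, and the representation is cuspidal by \cite{Wa}.)

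\subsection{The Siegel operator}\label{ssec: Siegel}

Put $\tl=(\lambda,m)$. This has type $(m,\alpha+1)$ and genus $g+1$. By \eqref{eqn: Fourier}, the formula $\Phi f(Z)=\lim_{y\to\infty}f(\diag(iy,Z))$ defines a map $\Phi\colon M_{\tl}\to M_{\lambda}$. The operator $\Phi^{r}$ is its iterate.

Take the constant term of $F_{f}$ along the standard parabolic subgroup of $G_{g+1}$ with Levi factor $\GL(1)\times G_{g}$. It retains the Fourier coefficients whose index has vanishing first row. By \eqref{eqn: Fourier}, it is homogeneous of degree $m$ under $\R_{>0}\subset\GL(1,\A)$. Its value at $(a,x)\in\A^{\times}\times G_{g}(\A)$ is thus a finite sum
\[
|a|^{m}\sum_{\chi}\chi(a)F_{\Phi_{\chi}f}(x), \qquad \Phi_{\chi}f\in M_{\lambda},
\]
over Hecke characters $\chi$ of finite order, and $\Phi=\sum_{\chi}\Phi_{\chi}$. By Frobenius reciprocity, $\Phi_{\chi}$ corresponds to a homomorphism
\begin{equation}\label{eqn: induction}
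M_{\tl}\to \chi|\cdot|^{-\alpha-1}\rtimes M_{\lambda}
\end{equation}
of representations of $G_{g+1}(\Af)$. We have $\Phi_{\chi}f=\Phi f_{\chi}$, where $f_{\chi}$ is the $\chi$-component of $f$ under $\hat{\Z}^{\times}\subset\GL(1,\Af)$. If $f$ has level $N$, so has $f_{\chi}$.

\subsection{Theta series}\label{ssec: theta}

Let $V$ be a positive-definite quadratic space over $\Q$ of dimension $2m$, and put $\mu=\lambda-(m^{g})$. Let $P\colon V_{\R}^{g}\to\C^{g}_{\mu}$ be a pluriharmonic polynomial with $P(xA)=\rho_{\mu}({}^{t}\!A)P(x)$ for $A\in\GL(g,\R)$. For a Schwartz function $\varphi$ on $V(\Af)^{g}$, the theta series
\[
\theta_{\varphi,P}(Z)=\sum_{x\in V^{g}}\varphi(x)P(x)\exp(\pi i\tr((x,x)Z))
\]
belongs to $M_{\lambda}$. We denote by $\Theta_{\lambda}$ the span of these series for all $V$, $\varphi$ and $P$. It is stable under $G(\Af)$, which acts on $\varphi$ by the Weil representation.

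\begin{lemma}\label{lem: theta}
$\Phi(\Theta_{\tl})=\Theta_{\lambda}$.
\end{lemma}

\begin{proof}
The Siegel operator restricts $\varphi$ and $P$ to $\{0\}\times V^{g}$. Restriction is surjective on the functions $\varphi$. By Kashiwara--Vergne \cite{KV}, in either genus the polynomials $P$ form an irreducible representation of ${\rm O}(V_{\R})$. Restriction is equivariant, and it is nonzero because the lowest weight component of $P$ involves only the last $m$ vector variables. So it is surjective.
\end{proof}

\section{The doubling integral for non-cuspidal forms}\label{sec: doubling}

In this section $\lambda$ is any weight of type $(m,\alpha)$ with $\alpha>0$. We extend the pole criterion of Kudla--Rallis \cite{KR} to all constituents of $M_{\lambda}$. Here $L^{S}(s,\pi\times\chi)$ is the twisted standard $L$-function of degree $2g+1$, without the factors at a finite set $S$ of places.

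\begin{proposition}\label{prop: pole}
Let $\pi$ be a constituent of $M_{\lambda}$ and $\chi$ be a quadratic Hecke character, nontrivial if $m=1$. Suppose that $L^{S}(s,\pi\times\chi)$ has a pole at $s=\alpha+1$ for all sufficiently large $S$. Then $\pf$ is not orthogonal to $\Theta_{\lambda}$.
\end{proposition}

\subsection{Siegel Eisenstein series}\label{ssec: Eisenstein}

Let $W_{+}$ be the standard symplectic space $\Q^{2g}$ and $W_{-}$ be the same space with the opposite form. We put $H=\Sp(W_{+}\oplus W_{-})$ and embed $G$ in $H$ as $\Sp(W_{+})$. We use the standard maximal compact subgroup of $H(\A)$, which contains those of the two factors. Let $Q\subset H$ be the stabilizer of the diagonal $\Delta$. The map $Qh\mapsto h^{-1}\Delta$ identifies $Q\backslash H$ with the variety of Lagrangian subspaces. Those which meet $W_{+}$ trivially form an open orbit of $G$ with trivial stabilizers.

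Let $I(s)=\otimes_{v}I_{v}(s)$ be the space of functions on $H(\A)$, finite under the maximal compact subgroup, which transform on the left under $q\in Q(\A)$ by $\chi(\det q|_{\Delta})\,|\det q|_{\Delta}|^{s+g+1/2}$. For a standard section $\xi=(\xi_{s})$ we form the Eisenstein series $E(h,s,\xi)=\sum_{Q(\Q)\backslash H(\Q)}\xi_{s}(\gamma h)$. We put
\[
s_{0}=\alpha+1/2=g+1/2-m.
\]
For a quadratic space $V_{v}$ over $\Q_{v}$ of dimension $2m$, let $R(V_{v})$ be the space of ${\rm O}(V_{v})$-coinvariants of the Weil representation of $H(\Q_{v})$. At the real place we use the Fock model, normalized so that positive-definite spaces give lowest weight modules of $G(\R)$. We need the following known facts, under the assumption on $\chi$ in Proposition \ref{prop: pole}.

(E1) The series $E(h,s,\xi)$ is meromorphic in $s$. Away from its poles it has uniform moderate growth, locally uniformly in $s$ (\cite{MW} IV.1). It has at most a simple pole at $s_{0}$, and the residue is an equivariant map ${\rm Res}$ from $I(s_{0})$ to automorphic forms (\cite{KR} \S 1).

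(E2) For each $v$ there is a surjection $I_{v}(s_{0})\to\bigoplus R(V_{v})$, the sum running over the spaces of dimension $2m$ and discriminant character $\chi_{v}$. The map ${\rm Res}$ factors through the tensor product of these surjections. It vanishes on $\otimes_{v}R(V_{v})$ unless $(V_{v})$ comes from a quadratic space $V$ over $\Q$. If $V$ is anisotropic, it sends $\otimes_{v}R(V_{v})$ to integrals of theta functions of $V$ over ${\rm O}(V)(\Q)\backslash{\rm O}(V)(\A)$. This is the regularized Siegel--Weil formula (\cite{KR} \S\S 2--6).

(E3) For an irreducible unitary representation $\sigma_{v}$ of $G(\Q_{v})$, the operator
\[
Z_{v}(s)=\int_{G(\Q_{v})}\xi_{v,s}(x)\sigma_{v}(x)\,dx
\]
converges for ${\rm Re}(s)\gg0$ and continues meromorphically. With unramified data it multiplies the spherical vector by $L(s+1/2,\sigma_{v}\times\chi_{v})/b_{v}(s)$, where
\[
b_{v}(s)=L(s+g+1/2,\chi_{v})\prod_{j=1}^{g}\zeta_{v}(2s+2j-1).
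\]
At the real place there are a standard section and a $K$-finite vector $w$ such that $Z_{\infty}(s)w$ does not vanish at $s_{0}$, a pole being allowed (\cite{PSR}, \cite{KR} \S 7.2).

\subsection{Convergence}\label{ssec: convergence}

For a general section, the integral of $E(\cdot,s,\xi)$ against a non-cuspidal form need not converge near $s_{0}$. We use sections supported in the open orbit, a common device in the doubling method. The point is that they remove the exponents which cause divergence.

\begin{lemma}\label{lem: convergence}
Let $\xi=\otimes_{v}\xi_{v}$ be a standard section such that $\xi_{p}$ is supported in the open orbit $Q(\Q_{p})G(\Q_{p})$ for some prime $p$. Then for every $\phi\in\mathcal{A}_{\lambda}$ the integral
\[
Z(s,\xi,\phi)=\int_{[G]}E(x,s,\xi)\overline{\phi(x)}\,dx
\]
converges absolutely and locally uniformly on ${\rm Re}(s)>0$, away from the poles of $E$.
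\end{lemma}

\begin{proof}
For $1\leq r\leq\alpha$ let $J\subset W_{+}$ be spanned by the first $r$ vectors of the standard symplectic basis, and $J'\subset W_{+}$ by the dual vectors. Let $U$ be the unipotent radical of the stabilizer of $J$ in $H$, and $E_{r}$ be the constant term of $E=E(\cdot,s,\xi)$ along $U$. We claim that
\begin{equation}\label{eqn: homogeneous}
E_{r}(ax)=(\det a)^{g+1/2-s}E_{r}(x), \qquad x\in G(\A),
\end{equation}
for $a\in\GL(J_{\R})\subset G(\R)$ of positive determinant.

It is enough to check this for ${\rm Re}(s)\gg0$. Then $E_{r}(x)$ is the integral of $\sum_{\gamma}\xi_{s}(\gamma ux)$ over $u\in U(\Q)\backslash U(\A)$. Put $\Lambda=\gamma^{-1}\Delta$. Since $u$ acts trivially on $J$, the Lagrangian subspace attached to $\gamma u_{p}x_{p}$ contains $x_{p}^{-1}(\Lambda\cap J)$, which lies in $W_{+}\otimes\Q_{p}$. By the support condition, only the terms with $\Lambda\cap J=0$ survive. The $U(\Q)$-orbits of such $\Lambda$ are represented by the spaces $J'\oplus\Lambda'$ with $\Lambda'$ Lagrangian in $(J\oplus J')^{\perp}$. So $E_{r}(x)$ is a sum of integrals
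\[
\int_{U_{\Lambda}(\A)\backslash U(\A)}\xi_{s}(\gamma ux)\,du, \qquad \gamma^{-1}\Delta=\Lambda=J'\oplus\Lambda',
\]
where $U_{\Lambda}$ is the stabilizer of $\Lambda$. The element $a$ preserves $\Lambda$ and acts on it with determinant $(\det a)^{-1}$. It acts on the tangent space ${\rm Sym}^{2}J\oplus{\rm Hom}(\Lambda',J)$ of $U_{\Lambda}\backslash U$ with determinant $(\det a)^{(r+1)+(2g-r)}$. The total exponent is $-(s+g+1/2)+2g+1$, which proves \eqref{eqn: homogeneous}.

Now let $t\in A^{+}$, $\omega\in\Omega$ and $\sigma={\rm Re}(s)>0$. All the estimates below are locally uniform in $s$. By (E1) and \eqref{eqn: homogeneous}, there is $C>0$ such that
\begin{equation}\label{eqn: main term}
|E(t\omega)|\ll t_{1}^{C}, \qquad |E_{r}(t\omega)|\ll (t_{1}\cdots t_{r})^{g+1/2-\sigma}\,t_{r+1}^{C}.
\end{equation}
As an element of $H(\R)$, $t$ has coordinates $(t_{1},\cdots,t_{g},1,\cdots,1)$ and so lies in a closed positive chamber. The approximation by constant terms (\cite{MW} Lemma I.2.10) gives, for every $R$,
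\begin{equation}\label{eqn: error term}
|E(t\omega)-E_{r}(t\omega)|\ll t_{1}^{C}\,(t_{r}/t_{r+1})^{-R}.
\end{equation}

We bound the integrand on the right of \eqref{eqn: Siegel set} for $F=|E\phi|$. Fix $\varepsilon>0$ with $\varepsilon(C+m\alpha)\leq1/4$. If $t_{r+1}>t_{r}^{\varepsilon}$ for all $r\leq\alpha$, then $t_{\alpha+1}\geq t_{1}^{\varepsilon^{\alpha}}$, and the integrand is $O(t_{1}^{-1})$ by Lemma \ref{lem: growth}. Otherwise let $r\leq\alpha$ be minimal with $t_{r+1}\leq t_{r}^{\varepsilon}$. Then $t_{r}/t_{r+1}\geq t_{1}^{(1-\varepsilon)\varepsilon^{\alpha}}$, so $E-E_{r}$ contributes $O(t_{1}^{-1})$ by \eqref{eqn: error term}. By Lemma \ref{lem: growth} and \eqref{eqn: main term}, the contribution of $E_{r}$ is
\[
\ll \; t_{r+1}^{C+m\alpha}\prod_{i=1}^{r}t_{i}^{c_{i}}, \qquad c_{i}=2i-\alpha-\sigma-3/2.
\]
For $1\leq j\leq r$ we have
\[
c_{1}+\cdots+c_{j}=j(j-\alpha-\sigma-1/2)\leq-1/2.
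\]
Since $t_{1}\geq\cdots\geq t_{r}\geq1$, partial summation bounds the product by $t_{1}^{-1/2}$. The integrand is therefore $O(t_{1}^{-1/4})$ in all cases, and this is integrable over $A^{+}$ with respect to $d^{\times}t$.
\end{proof}

\subsection{The signature}\label{ssec: signature}

The residue in (E2) involves quadratic spaces of several signatures. The next lemma excludes all but one of them.

\begin{lemma}\label{lem: signature}
Suppose that $L(\lambda)$ is a quotient of the Fock model of $G(\R)$ for a real quadratic space of signature $(n_{+},n_{-})$ with $n_{+}+n_{-}=2m$. Then $n_{-}=0$.
\end{lemma}

\begin{proof}
By Howe \cite{Ho2}, some $K$-type $\nu$ of $L(\lambda)$ occurs in the space of joint harmonics. By the description of that space (\cite{KV}, \cite{Pa}), the positive entries of $\nu-(m-n_{-})(1^{g})$ form a partition with at most $n_{+}$ boxes in its first two columns. On the other hand, $\nu$ occurs in $\C^{g}_{\lambda}\otimes{\rm Sym}(\mathfrak{p}^{+})$, so $\nu_{i}\geq\lambda_{i}$ for all $i$. If $n_{-}>0$, the partition has $g$ rows, and the first $m$ of them have length at least $2$. This gives $g+m\leq n_{+}<2m$, which is impossible.
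\end{proof}

\subsection{Proof of Proposition \ref{prop: pole}}\label{ssec: proof pole}

We apply (E3) to the complex conjugate $\bar{\pi}$, which has the same Satake parameters as $\pi$. Choose $\xi_{\infty}$ and $w\in\bar{\pi}_{\infty}$ as there. The function $Z_{\infty}(s)w$ takes values in a finite-dimensional space, because $\xi_{\infty}$ is finite under the maximal compact subgroup of $\Sp(W_{-})(\R)$. Let $w'\ne0$ be its leading Laurent coefficient at $s_{0}$; it occurs in degree $\leq 0$. Since $G(\Q)G(\Af)$ is dense in $G(\A)$, there is a pure tensor $u=\otimes_{p}u_{p}\in\bar{\pi}_{\rm fin}$ such that the automorphic form $w'\otimes u$ is nonzero at the identity.

Take $S$ large, so that it contains $\infty$ and at least one prime, and $u_{p}$, $\chi_{p}$ are unramified outside $S$. For $p\notin S$ let $\xi_{p}$ be the spherical section. For a prime $p\in S$ choose an open subgroup $C_{p}\subset G(\Z_{p})$ fixing $u_{p}$, and let $\xi_{p}$ be the standard section which is supported on $Q(\Q_{p})C_{p}$ and equals $1$ on $C_{p}$. Define $\phi\in\pi$ by $\bar{\phi}=w\otimes u$.

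For ${\rm Re}(s)\gg0$ the support condition gives $E(x,s,\xi)=\sum_{\gamma\in G(\Q)}\xi_{s}(\gamma x)$ on $G(\A)$. Since $\phi$ has moderate growth, we may unfold:
\[
Z(s,\xi,\phi)=\int_{G(\A)}\xi_{s}(x)\overline{\phi(x)}\,dx
=c\,\frac{L^{S}(s+1/2,\pi\times\chi)}{b^{S}(s)}\,(Z_{\infty}(s)w\otimes u)(1)
\]
with $c>0$. By Lemma \ref{lem: convergence}, the outer terms agree on ${\rm Re}(s)>0$. The Euler product $b^{S}(s)$ converges at $s_{0}$. Hence $Z(s,\xi,\phi)$ has a pole at $s_{0}$. Integrating over a small circle around $s_{0}$ and using (E1), we see that this pole is simple and that its residue is the absolutely convergent integral
\begin{equation}\label{eqn: pairing}
\int_{[G]}{\rm Res}(\xi)(x)\overline{\phi(x)}\,dx \; \ne \; 0.
\end{equation}

We now keep the finite components of $\xi$ and $\phi$ fixed and vary the real ones. The integral in \eqref{eqn: pairing} always converges absolutely, by the same argument. In particular the derivatives of its integrand are integrable, so it is a $(\mathfrak{g},K)$-invariant pairing between $I_{\infty}(s_{0})$ and $L(\lambda)$. By (E2) it is nonzero for some $\xi_{\infty}$ whose image lies in a single summand $R(V_{\infty})$. This yields a nonzero homomorphism $R(V_{\infty})\to L(\lambda)$ of $(\mathfrak{g},K)$-modules. The Fock model of $H(\R)$ restricts to a direct sum of copies of that of $G(\R)$. So $V_{\infty}$ is positive-definite by Lemma \ref{lem: signature}.

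For this $\xi$, (E2) expresses ${\rm Res}(\xi)$ as a finite sum of theta integrals of positive-definite spaces $V$. A theta function on $H(\A)$ restricts to a finite sum of products of theta functions on the two factors. Carrying out the integration over the compact quotient of ${\rm O}(V)(\A)$, we find that ${\rm Res}(\xi)|_{G(\A)}$ is a finite sum of theta functions $\theta$ of positive-definite spaces of dimension $2m$, with real data in the Fock model.

Any such function satisfies $|\theta(t\omega)|\ll(t_{1}\cdots t_{g})^{m}$. By Lemma \ref{lem: growth}, its inner product with $\pi$ converges and is again invariant. By \eqref{eqn: pairing} this pairing is nonzero for some $V$. The Fock model of a positive-definite space is a direct sum of irreducible lowest weight modules, whose lowest $K$-types are given by pluriharmonic polynomials \cite{KV}. So the pairing is nonzero on a summand isomorphic to $L(\lambda)$, and hence on its lowest $K$-type. The corresponding theta functions are components of functions $F_{f}$ with $f\in\Theta_{\lambda}$. This proves Proposition \ref{prop: pole}. \qed

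\section{Arthur parameters}\label{sec: Arthur}

In this section we compare the Arthur parameters of holomorphic forms with the condition $e(\lambda)\leq2\alpha$, and prove the equivalences in Theorem \ref{thm: main}.

\subsection{The classification}\label{ssec: classification}

A \textit{parameter} for $G_{g}$ is a formal sum $\psi=\boxplus_{i}\,\Pi_{i}[d_{i}]$ of distinct terms. Here $\Pi_{i}$ is a self-dual cuspidal representation of $\GL(n_{i},\A)$, orthogonal if $d_{i}$ is odd and symplectic if $d_{i}$ is even. One requires that $\sum n_{i}d_{i}=2g+1$ and that the central characters satisfy $\prod\omega_{\Pi_{i}}^{d_{i}}=1$. We call $n_{i}$ the \textit{rank} of the summand. Let ${\rm supp}(\psi)$ be the multiset of the cuspidal representations
\[
\Pi_{i}|\cdot|^{j}, \qquad j=(d_{i}-1)/2,\; (d_{i}-3)/2,\; \cdots,\; -(d_{i}-1)/2.
\]
It determines $\psi$. By Jacquet--Shalika \cite{JS}, such a multiset is in turn determined by the union of its Satake parameters at almost all primes.

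Arthur (\cite{Ar} Theorems 1.5.1 and 1.5.2) attaches to $\psi$ a finite abelian group $\mathcal{S}_{\psi}$, a character $\varepsilon_{\psi}$ of it, and at each place a packet of representations, each of which carries a character of $\mathcal{S}_{\psi}$. The discrete spectrum of $G$ is the sum, over all $\psi$, of the tensor products of members of these packets whose characters multiply to $\varepsilon_{\psi}$. The Satake parameters of such a product are those of ${\rm supp}(\psi)$ at almost all primes.

Suppose that the infinitesimal character of $\psi$ consists of $2g+1$ distinct integers. The exponents of $\Pi_{i,\infty}$ then lie in $\frac{1}{2}\Z$, and have absolute value less than $1/2$ by \cite{JS}. So $\Pi_{i,\infty}$ is tempered. Since $0$ occurs only once in the infinitesimal character, the localization of $\psi$ at the real place has the form
\begin{equation}\label{eqn: AJ}
\psi_{\infty}=\epsilon[2a+1]\oplus\bigoplus_{j}\delta_{j}[e_{j}],
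\end{equation}
where $\epsilon$ is a character and the $\delta_{j}$ are irreducible $2$-dimensional representations of the Weil group of $\R$. By Arancibia--M{\oe}glin--Renard \cite{AMR}, the packet of $\psi_{\infty}$ is an Adams--Johnson packet. It consists of the Vogan--Zuckerman modules $A_{\mathfrak{q}}$ with this infinitesimal character whose Levi subgroups are
\[
\prod_{j}{\rm U}(e_{j}^{+},e_{j}^{-})\times\Sp(2a,\R), \qquad e_{j}^{+}+e_{j}^{-}=e_{j}.
\]

\subsection{Parameters of holomorphic forms}\label{ssec: parameters}

Let $\lambda$ be regular of type $(m,\alpha)$. The infinitesimal character of $L(\lambda)$ is
\begin{equation}\label{eqn: infinitesimal}
0,\; \pm1,\; \cdots,\; \pm\alpha,\; \pm w_{m},\; \cdots,\; \pm w_{1}, \qquad w_{i}=\lambda_{i}-i>\alpha.
\end{equation}
The longest run of consecutive integers among the $w_{i}$ has length $e(\lambda)$.

\begin{lemma}\label{lem: real packet}
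If \eqref{eqn: AJ} has infinitesimal character \eqref{eqn: infinitesimal}, its packet contains $L(\lambda)$ if and only if $a=\alpha$.
\end{lemma}

\begin{proof}
Let $\mathfrak{u}$ be the nilradical of $\mathfrak{q}$. Looking at the long roots, we see that $\mathfrak{u}\cap\mathfrak{p}^{-}=0$ exactly when all $e_{j}^{-}$ vanish. In that case $\mathfrak{u}\cap\mathfrak{p}^{+}$ has dimension $k(a)$, the sum of its roots is $\lambda(a)$, and $A_{\mathfrak{q}}$ is a lowest weight module. If $a=\alpha$, its lowest $K$-type is $(\lambda-\lambda(\alpha))+\lambda(\alpha)$ by \cite{VZ} \S 5, so it is $L(\lambda)$. In particular $L(\lambda)$ is a module $A_{\mathfrak{q}}$ with Levi subgroup ${\rm U}(1)^{m}\times\Sp(2\alpha,\R)$.

Conversely, the pair $(\dim\mathfrak{u}\cap\mathfrak{p}^{+},\dim\mathfrak{u}\cap\mathfrak{p}^{-})$ depends only on the module, being the Hodge type of its lowest cohomology group (\cite{VZ} \S 6). For $L(\lambda)$ it is $(k(\alpha),0)$. Thus $A_{\mathfrak{q}}\simeq L(\lambda)$ implies $k(a)=k(\alpha)$, so $a=\alpha$.
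\end{proof}

For any weight $\lambda$ of type $(m,\alpha)$, regular or not, let $M_{\lambda}^{\circ}\subset M_{\lambda}$ be the sum of the $\pf$ whose parameter has the form
\begin{equation}\label{eqn: good}
\chi[2\alpha+1]\boxplus\Pi_{1}[d_{1}]\boxplus\cdots\boxplus\Pi_{l}[d_{l}], \qquad n_{i}>1, \quad d_{i}\leq2\alpha,
\end{equation}
with $\chi$ a quadratic character. This space is zero if $\alpha=0$.

\begin{lemma}\label{lem: all good}
If $\lambda$ is regular and $e(\lambda)\leq2\alpha$, then $M_{\lambda}=M_{\lambda}^{\circ}$.
\end{lemma}

\begin{proof}
Let $\psi$ be the parameter of a constituent. By Lemma \ref{lem: real packet} we have $a=\alpha$ in \eqref{eqn: AJ}. So each $\delta_{j}[e_{j}]$ accounts for a run of $e_{j}$ consecutive integers among the $w_{i}$, and $e_{j}\leq e(\lambda)\leq2\alpha$. The summand of $\psi$ which contains $\epsilon[2\alpha+1]$ therefore contains no $\delta_{j}[e_{j}]$, and has rank $1$. The other summands are made up of terms $\delta_{j}[e_{j}]$. They have even rank and $d_{i}\leq2\alpha$.
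\end{proof}

\begin{proposition}\label{prop: good theta}
For every weight $\lambda$ of type $(m,\alpha)$ we have $M_{\lambda}^{\circ}\subset\Theta_{\lambda}$.
\end{proposition}

\begin{proof}
Let $\pi$ have parameter \eqref{eqn: good}. For large $S$,
\[
L^{S}(s,\pi\times\chi)=\prod_{j=-\alpha}^{\alpha}\zeta^{S}(s+j)\cdot\prod_{i=1}^{l}\prod_{j}L^{S}(s+j,\Pi_{i}\otimes\chi),
\]
where $|j|\leq(d_{i}-1)/2\leq\alpha-1/2$ in the last product. At $s=\alpha+1$ the factor $\zeta^{S}(s-\alpha)$ has a pole. All the other factors are evaluated at points $\geq3/2$, where their Euler products converge absolutely \cite{JS}. So $L^{S}(s,\pi\times\chi)$ has a pole at $\alpha+1$. If $m=1$, then $l=1$ and $\chi$ is the central character of an orthogonal cuspidal representation of $\GL(2,\A)$, which is nontrivial.

By Proposition \ref{prop: pole}, no irreducible subrepresentation of $M_{\lambda}^{\circ}$ is orthogonal to $\Theta_{\lambda}$. Since $M_{\lambda}^{\circ}$ is a sum of isotypic components of $M_{\lambda}$, it is the sum of its intersections with $\Theta_{\lambda}$ and $\Theta_{\lambda}^{\perp}$. The second intersection is zero.
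\end{proof}

\subsection{Parameters and the Siegel operator}\label{ssec: parameter Siegel}

The next lemma gives an obstruction to being a boundary value. It does not require regularity.

\begin{lemma}\label{lem: obstruction}
Let $\tilde{\pi}$ and $\pi$ be constituents of $M_{\tl}$ and $M_{\lambda}$ with parameters $\tilde{\psi}$ and $\psi$. Suppose that $\Phi_{\chi}(\tpf)$ is not orthogonal to $\pf$. Then
\begin{equation}\label{eqn: support}
{\rm supp}(\tilde{\psi})={\rm supp}(\psi)\cup\{\chi|\cdot|^{-\alpha-1},\ \chi^{-1}|\cdot|^{\alpha+1}\},
\end{equation}
and both $\tilde{\psi}$ and $\psi$ have a summand of the form $\chi[d]$.
\end{lemma}

\begin{proof}
By \eqref{eqn: induction}, $\tpf$ embeds in $\chi|\cdot|^{-\alpha-1}\rtimes\pf$. Comparing Satake parameters gives \eqref{eqn: support}. Hence $\tilde{\psi}$ has a summand $\chi[d]$ with $d$ odd. Then $\chi$ itself belongs to ${\rm supp}(\tilde{\psi})$, and by \eqref{eqn: support} it belongs to ${\rm supp}(\psi)$.
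\end{proof}

\subsection{Symmetric squares}\label{ssec: symmetric square}

We now show that this obstruction occurs as soon as the weight leaves room for it.

\begin{proposition}\label{prop: exotic}
If $\lambda$ is regular and $e(\lambda)>2\alpha$, then $M_{\lambda}$ has a constituent whose parameter has no summand of rank $1$.
\end{proposition}

\begin{proof}
The integers $w_{i}$ in \eqref{eqn: infinitesimal} contain a run $w-\alpha,\cdots,w+\alpha$. Let $v_{1},\cdots,v_{l}$ be the remaining ones, so that $l=m-2\alpha-1$. Take an elliptic newform of weight $w+1\geq2$ without complex multiplication, of any level and character. Its adjoint lift $\Pi$ is an orthogonal cuspidal representation of $\GL(3,\A)$ with trivial central character \cite{GJ}. It has infinitesimal character $\{0,\pm w\}$, and is tempered at all places by Deligne's theorem.

Let $F$ be an imaginary quadratic field with quadratic character $\omega_{F}$, and $\ell$ be an inert prime at which $\Pi$ is unramified. The compact group $\C^{\times}/\R^{\times}\times F_{\ell}^{\times}/\Q_{\ell}^{\times}$ embeds in $\A_{F}^{\times}/F^{\times}\A^{\times}$. So there are characters $\eta_{1},\cdots,\eta_{l}$ of the latter group such that $\eta_{j,\infty}(z)=(z/\bar{z})^{v_{j}}$ and the $2l$ local characters $\eta_{j,\ell}^{\pm1}$ are distinct. The automorphic induction $\tau_{j}$ of $\eta_{j}$ is an orthogonal cuspidal representation of $\GL(2,\A)$ with central character $\omega_{F}$. Thus
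\[
\psi=(\Pi\otimes\omega_{F}^{l})[2\alpha+1]\boxplus\tau_{1}[1]\boxplus\cdots\boxplus\tau_{l}[1]
\]
is a parameter for $G_{g}$ with infinitesimal character \eqref{eqn: infinitesimal}. Its real packet contains $L(\lambda)$ by Lemma \ref{lem: real packet}.

The group $\mathcal{S}_{\psi}\simeq(\Z/2)^{l}$ is generated by the elements acting as $-1$ on one of the $\tau_{j}$. Let $\phi_{\ell}$ be the Langlands parameter associated to $\psi_{\ell}$. The parameters of the $\tau_{j,\ell}$ are distinct irreducible orthogonal summands of $\phi_{\ell}$, each of multiplicity one. So $\mathcal{S}_{\psi}$ injects into the component group of $\phi_{\ell}$. Every character of that group is carried by a member of the $L$-packet of $\phi_{\ell}$. This $L$-packet is contained in the packet of $\psi_{\ell}$, compatibly with the characters (\cite{Ar} Theorem 1.5.1 and Proposition 7.4.1).

We take $\pi_{\infty}=L(\lambda)$, and at the primes $p\ne\ell$ any members $\pi_{p}$ of the packets, almost all spherical. We can then choose $\pi_{\ell}$ so that the product of the characters is $\varepsilon_{\psi}$. The representation $\otimes_{v}\pi_{v}$ occurs in the discrete spectrum, and so is a constituent of $M_{\lambda}$.
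\end{proof}

\begin{example}
Let $g=3\alpha+1$ and $\lambda=\lambda(\alpha)$. Then $l=0$, the newform has weight $2\alpha+2$, and $\mathcal{S}_{\psi}$ is trivial. A newform of level one therefore gives a constituent which is spherical at all primes. The discriminant function gives in this way a form of degree $121$ for $\Sp(32,\Z)$.
\end{example}

\subsection{The equivalences in Theorem \ref{thm: main}}\label{ssec: equivalences}

The implication $(1)\Rightarrow(2)$ follows from Lemma \ref{lem: all good} and Proposition \ref{prop: good theta}, and $(2)\Rightarrow(3)$ follows from Lemma \ref{lem: theta}.

Suppose that (1) fails, and let $\pi$ be as in Proposition \ref{prop: exotic}. By Lemma \ref{lem: obstruction}, $\pf$ is orthogonal to the image of every $\Phi_{\chi}$. So it is orthogonal to $\Phi(M_{\tl})$, which contains $\Theta_{\lambda}$. In particular (3) fails. It remains to see that $\pf$ consists of cusp forms. For $\alpha=0$ this holds by definition. For $\alpha>0$ we apply Lemma \ref{lem: obstruction} with $\pi$ in the role of $\tilde{\pi}$, and find $\Phi(\pf)=0$. Since $\pf$ is stable under translation by $G(\Af)$, its elements vanish at all cusps.

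\begin{remark}\label{remark: beyond}
Let $\alpha>0$ and $e(\lambda)=2\alpha+1$. Then all summands of a parameter have $d_{i}\leq 2\alpha+1$. Cuspidal $L$-functions of $\GL(n)$ do not vanish at $s=1$ \cite{JS0}, so the proof of Proposition \ref{prop: good theta} applies to every constituent whose parameter has a summand of rank $1$. By Lemma \ref{lem: obstruction}, both $\Theta_{\lambda}$ and $\Phi(M_{\tl})$ are equal to the sum of these constituents. For $g=3\alpha+1$ and $\lambda=\lambda(\alpha)$, the orthogonal complement consists exactly of the forms with parameter $\Pi[2\alpha+1]$, where $\Pi$ has rank $3$.

If $e(\lambda)>2\alpha+1$, a summand $\Pi_{i}[2\alpha+2]$ may occur. It contributes the central value $L^{S}(1/2,\Pi_{i}\otimes\chi)$, which can cancel the pole. Our argument does not decide these cases.
\end{remark}

\section{Fixed level}\label{sec: level}

In this section we show that a form can be lifted through the Siegel operator without raising its level. Let $N$ be odd or divisible by $8$, and $K_{g}(N)$ be the closure of $\G_{g}(N)$ in $G_{g}(\Af)$.

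\begin{proposition}\label{prop: level}
Let $\lambda$ be any weight of type $(m,\alpha)$. Every element of $M_{\lambda}^{\circ}$ of level $N$ is the image under $\Phi$ of an element of $M_{\tl}^{\circ}$ of level $N$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop: good theta} and Lemma \ref{lem: theta}, $M_{\lambda}^{\circ}$ is contained in the sum of the subrepresentations $B=\Phi_{\chi}(\tpf)$, where $\tilde{\pi}$ runs over the constituents of $M_{\tl}$. By \eqref{eqn: support}, all constituents of a given $B$ have the same parameter. Hence $M_{\lambda}^{\circ}$ is the sum of those $B$ which it contains. Taking $K_{g}(N)$-invariants is exact, so we may consider a single $B\subset M_{\lambda}^{\circ}$ with $B^{K_{g}(N)}\ne0$.

By Lemma \ref{lem: obstruction}, $\chi$ is the character in the parameter \eqref{eqn: good} of $B$. The parameter of $\tilde{\pi}$ is obtained from \eqref{eqn: good} by replacing $\chi[2\alpha+1]$ by $\chi[2\alpha+3]$. Thus $\tpf\subset M_{\tl}^{\circ}$. In view of the end of \S\ref{ssec: Siegel}, it suffices to prove
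\begin{equation}\label{eqn: level}
B^{K_{g}(N)}\subset\Phi_{\chi}\bigl(\tpf^{K_{g+1}(N)}\bigr).
\end{equation}

Choose an irreducible $\pf\subset B$ with a nonzero vector of level $N$, and let $p\nmid N$. Since $\pi_{p}$ is spherical, the parameter \eqref{eqn: good} is unramified at $p$ and gives the Satake parameter of $\pi_{p}$ (\cite{Ta} Lemma 4.1.1). In particular $\chi$ is unramified outside $N$. As $\chi$ is quadratic, our assumption on $N$ implies that its conductor divides $N$.

We claim that $\tilde{\pi}_{p}$ is spherical for $p\nmid N$. By the Langlands classification,
\[
\pi_{p}\hookrightarrow\nu_{1}|\cdot|^{x_{1}}\times\cdots\times\nu_{k}|\cdot|^{x_{k}}\rtimes\tau, \qquad x_{1}\leq\cdots\leq x_{k}<0,
\]
with $\nu_{i}$ unitary and unramified, and $\tau$ tempered and spherical. The exponents of $\Pi_{i,p}$ are less than $1/2$ in absolute value \cite{JS}, and $d_{i}\leq2\alpha$. So all $x_{i}\geq-\alpha$. By \eqref{eqn: induction} we obtain
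\[
\tilde{\pi}_{p}\hookrightarrow\chi_{p}|\cdot|^{-\alpha-1}\times\nu_{1}|\cdot|^{x_{1}}\times\cdots\times\nu_{k}|\cdot|^{x_{k}}\rtimes\tau,
\]
and the exponents are still in increasing order. Therefore $\tilde{\pi}_{p}$ is the Langlands subrepresentation. It is spherical because the inducing data are.

Let $K_{g}^{N}=\prod_{p\nmid N}G_{g}(\Z_{p})$, and let $B_{0}\subset B^{K_{g}^{N}}$ be the image under $\Phi_{\chi}$ of the $K_{g+1}^{N}$-invariant part of $\tpf$. By the Iwasawa decomposition, for $p\nmid N$ the spherical vector generates $\tilde{\pi}_{p}$ under the parabolic subgroup. Hence $B_{0}$ generates $B$ under the groups $G_{g}(\Q_{p})$ with $p\nmid N$, and generates $B^{K_{g}^{N}}$ under their spherical Hecke algebras. These algebras act by scalars: $B$ is semisimple, and by \eqref{eqn: induction} the Satake parameter at $p$ of each spherical constituent is determined by $\tilde{\pi}_{p}$ and $\chi_{p}$. Thus $B_{0}=B^{K_{g}^{N}}$.

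Finally, $B_{0}$ is a quotient of the Jacquet module of $\otimes_{p\mid N}\tilde{\pi}_{p}$, on which $\GL(1)$ acts by $\chi|\cdot|^{m}$. Since the conductor of $\chi$ divides $N$, the subspace $B^{K_{g}(N)}$ of $B_{0}$ is fixed by the intersection of $K_{g+1}(N)$ with the Levi factor. At the primes dividing $N$, the group $K_{g+1}(N)$ has an Iwahori factorization. By Jacquet's lemma (\cite{Ca} Theorem 3.3.3), its invariants in $\otimes_{p\mid N}\tilde{\pi}_{p}$ map onto the invariants of that intersection in the Jacquet module. This proves \eqref{eqn: level}.
\end{proof}

If $\lambda$ is regular with $e(\lambda)\leq2\alpha$, then $M_{\lambda}=M_{\lambda}^{\circ}$ by Lemma \ref{lem: all good}. Applying Proposition \ref{prop: level} $r$ times gives the surjectivity of $\Phi^{r}$ at level $N$. This completes the proof of Theorem \ref{thm: main}.

\begin{proof}[Proof of Theorem \ref{thm: forms}]
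For $g>1$ every arithmetic subgroup of $\Sp(2g,\Q)$ is a congruence subgroup. So the holomorphic $k(\alpha)$-forms of all levels make up $M_{\lambda(\alpha)}$. The weight $\lambda(\alpha)$ is regular with $e(\lambda(\alpha))=g-\alpha$, and this is at most $2\alpha$ exactly when $g\leq3\alpha$. This gives (1).

The weight $\lambda(\alpha)'$ is regular of type $(g-\alpha,\alpha-r)$, and $e(\lambda(\alpha)')=g-\alpha$. This is at most $2(\alpha-r)$ exactly when $2r\leq3\alpha-g$. Since the image of $\Phi^{r}$ is contained in that of $\Phi$, both assertions of (2) follow from Theorem \ref{thm: main} for this weight.
\end{proof}

\begin{remark}
Take $N=1$ and $r$ large in Theorem \ref{thm: main}. The forms of genus $g+r$ are then singular, and by Freitag \cite{Fr1} they are combinations of theta series of even unimodular lattices of rank $2m$. Hence the same is true of all forms of level one and regular weight $\lambda$ with $e(\lambda)\leq2\alpha$.
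\end{remark}

\end{document}
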